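\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\title{Global Stability of Polynomial Maps is Decidable\\ in Dimensions Two and Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Global asymptotic stability is known to be undecidable for polynomial vector fields in high dimension, and for continuous piecewise affine maps in dimension three. We consider the same problem for polynomial maps with rational coefficients, and give an algorithm that decides it in dimensions two and three, for all degrees. In these dimensions a fixed point is globally asymptotically stable if and only if it is linearly stable and the degrees of the iterates grow subexponentially. Our approach combines an arithmetic estimate for escaping orbits with a structure theorem, which shows that maps of subexponential degree growth are cascades of linear systems.
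\end{abstract}

\section{Introduction}

Difference equations with polynomial right hand side arise in control, in population dynamics and in the discretisation of differential equations. A basic question about such an equation is whether all of its solutions tend to a given stable equilibrium. Arnold asked whether the stability of a polynomial system with rational coefficients can be decided by an algorithm \cite{Arn}.

For differential equations the answer is negative. Korda \cite{Kor} proved that Lyapunov stability is undecidable in dimension five, leaving dimensions two to four open. Global asymptotic stability is undecidable in high dimension \cite{Kor}, even for homogeneous vector fields \cite{SLL}. In discrete time, global asymptotic stability is undecidable for continuous piecewise affine maps in dimension three \cite{BBKT}. For polynomial and rational maps there are procedures that search for a proof of stability, see e.g.\ \cite{HZ}, but a failed search is inconclusive. To our knowledge, no decision procedure for polynomial maps was known in any dimension greater than one.

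In this paper we solve the global form of Arnold's problem for polynomial maps in dimensions two and three. The deciding quantity is the growth of the degrees of the iterates. The closest earlier result is due to Korshunov \cite{Kors}, who showed that globally contracting polynomial automorphisms of $\C^2$ have bounded degrees, and gave an example in $\C^3$ with linear growth. Here the maps need not be invertible, and only real orbits are assumed to converge.

Maps of slow degree growth have been classified on surfaces by Diller and Favre \cite{DF}, and on the affine plane by Favre and Jonsson \cite{FJ}; see \cite{Hu} for degree growth in higher dimension. To treat dimension three we adapt techniques from the study of Seshadri constants. These are the use of vanishing theorems as in \cite{Dem}, the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL}, and its application to fibrations \cite{AI,HK,Nak}. Counting dimensions to find an invariant space of polynomials is an idea that appears in \cite{Ure}.

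\section{Setting of the Problem and Main Result}\label{sec:setting}

We study the orbits $x,f(x),f^2(x),\dots$ of a polynomial map $f:\R^n\to\R^n$ with $f(0)=0$. The origin is \emph{globally asymptotically stable} if it is Lyapunov stable and $f^k(x)\to0$ for every $x\in\R^n$. We call it \emph{linearly stable} if all eigenvalues of $Df(0)$ have modulus less than one.

For any polynomial map $f:\C^n\to\C^n$ put $d_k:=\max\{1,\deg f^k\}$. Since $d_{k+l}\le d_kd_l$, the \emph{dynamical degree}
\[
\lambda(f):=\lim_{k\to\infty}d_k^{1/k}\ge1
\]
exists. We will relate it to the following class of maps.

\begin{definition}[Cascade]\label{def:cascade}
The map $f$ is a cascade if there are polynomial maps $u_i:\C^n\to\C^{N_i}$, $i=1,\dots,s$, such that the coordinates $x_1,\dots,x_n$ are among the components of $u_s$, and
\begin{equation}\label{eq:cascade}
u_i\circ f=M_i(u_1,\dots,u_{i-1})\,u_i+b_i(u_1,\dots,u_{i-1}).
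\end{equation}
Here $M_i$ is a matrix and $b_i$ a vector of complex polynomials, which are constant for $i=1$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $n\le3$, and let $f:\R^n\to\R^n$ be a polynomial map with rational coefficients and $f(0)=0$. The following are equivalent:
\begin{enumerate}
\item The origin is globally asymptotically stable.
\item $f^k(x)\to0$ for every $x\in\R^n$.
\item The origin is linearly stable and $\lambda(f)=1$.
\item The origin is linearly stable and $f$ is a cascade.
\item There is $\theta<1$ such that $f^k=O(\theta^k)$ uniformly on each compact subset of $\C^n$.
\item There is a Lyapunov function $V:\R^n\to[0,\infty)$, extending to an entire function, with $V(f(x))-V(x)=-\|x\|^2$.
\end{enumerate}
Moreover, Algorithm \ref{alg} decides from the coefficients of $f$ whether these statements hold.
\end{theorem}

The point of statement 3 is that it does not refer to individual orbits. For example, the cascade
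\[
(x,y,z)\mapsto\big(\tfrac12x,\ (x+\tfrac12)y,\ (y+\tfrac12)z\big)
\]
is globally asymptotically stable, although $d_k$ grows like $k^2$. The map $(x,y)\mapsto(\frac12x,xy^2)$ is linearly stable and has no periodic point except the origin. However it has $\lambda=2$, and indeed the orbit of $(1,4)$ is unbounded.

In \S\ref{sec:stability} we relate stability to degree growth and to cascades, in any dimension. The algebraic framework is set up in \S\ref{sec:background}, and the algorithm is stated in \S\ref{sec:algorithm}. In \S\ref{sec:structure} we show that maps with $\lambda(f)=1$ and $n\le3$ are cascades, and from this we deduce Theorem \ref{thm:main} in \S\ref{sec:proof}. Throughout we write
\[
R:=\C[x_1,\dots,x_n],\qquad K:=\Frac R,\qquad \sigma P:=P\circ f,
\]
and give the zero polynomial degree $0$.

\section{Stability theorems for polynomial maps}\label{sec:stability}

\subsection{Escaping orbits}

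We use the inequality of Brudnyi and Ganzburg \cite{BG}: if $Q\subset\R^n$ is a convex body, $E\subset Q$ has positive measure and $P$ is a real polynomial of degree $d$, then
\begin{equation}\label{eq:remez}
\sup_Q|P|\le\big(4n|Q|/|E|\big)^d\sup_E|P|.
\end{equation}

\begin{theorem}\label{thm:escape}
Let $n$ be arbitrary. If $f$ has rational coefficients and $\lambda(f)>1$, then some orbit in $\R^n$ is unbounded.
\end{theorem}
\begin{proof}
Let $D$ be a common denominator of the coefficients, and $s_k:=d_0+\dots+d_{k-1}$. Writing $f^{k+1}=f^k\circ f$, we see by induction that $D^{s_k}f^k$ has integer coefficients.

Fix $1<\mu<\lambda(f)$. As $d_k\mu^{-k}\to\infty$, there are infinitely many $k$ with $d_j\le\mu^{j-k}d_k$ for all $j<k$. For these $k$ we have $s_k\le d_k/(\mu-1)$. So some component $P$ of $f^k$ contains a term $cx^\alpha$ with $|\alpha|=d_k$ and $|c|\ge C^{-d_k}$, where $C:=D^{1/(\mu-1)}$.

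Let $r:=32nC$ and $Q:=[-r,r]^n$. The Fourier coefficient of $P(r\cos\phi_1,\dots,r\cos\phi_n)$ at frequency $\alpha$ is $c(r/2)^{d_k}$. Hence $\sup_Q|P|\ge(16n)^{d_k}$. If all orbits were bounded, there would be a constant $B$ and a set $E\subset Q$ with $|E|\ge|Q|/2$ on which all iterates are bounded by $B$. Then \eqref{eq:remez} gives $2^{d_k}\le B$ for infinitely many $k$, a contradiction.
\end{proof}

\subsection{Cascades}

For cascades, local attraction implies global attraction. No assumption on the eigenvalues of $M_i(0)$ is needed.

\begin{theorem}\label{thm:attract}
Let $f$ be a cascade with $f(0)=0$, and suppose that $f^k\to0$ pointwise on a nonempty open set $U\subset\R^n$. Then there is $\theta<1$ such that $f^k=O(\theta^k)$ uniformly on each compact subset of $\C^n$.
\end{theorem}
\begin{proof}
For a polynomial or a vector of polynomials $P$, let $\rho(P)$ be the infimum of all $\rho>0$ such that $\sigma^kP=O(\rho^k)$ on each compact subset of $\C^n$. We claim that if $P(0)=0$ and $\mu\in\C$, then
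\begin{equation}\label{eq:rate}
\rho(P)\le\begin{cases}\max\{\rho(\sigma P-\mu P),|\mu|\},&|\mu|<1,\\ \rho(\sigma P-\mu P),&|\mu|\ge1.\end{cases}
\end{equation}
Variation of constants gives the first bound for every $\mu$. So we may assume $|\mu|\ge1$ and $|\mu|>\rho(Q)$, where $Q:=\sigma P-\mu P$. Then
\[
\mu^{-k}\sigma^kP=P+\sum_{j<k}\mu^{-j-1}\sigma^jQ
\]
converges to an entire function. This function vanishes on $U$, hence everywhere. Therefore $\sigma^kP=-\sum_{j\ge k}\mu^{k-j-1}\sigma^jQ$, which proves the claim.

Subtracting constants, we may assume $u_i(0)=0$, and then $b_i(0)=0$. We show $\rho(u_i)<1$ by induction. Let $z:=(u_1,\dots,u_{i-1})$ and $\vartheta:=\rho(z)<1$, with $\vartheta=0$ if $i=1$. Since $M_i(\sigma^kz)\to M_i(0)$ and $b_i(\sigma^kz)\to0$ locally uniformly, $\rho:=\rho(u_i)$ is finite.

Suppose $\rho\ge1$. By \eqref{eq:cascade}, $\rho(\sigma u_i-M_i(0)u_i)\le\vartheta\rho$. If $\chi$ is the characteristic polynomial of $M_i(0)$, the Cayley--Hamilton theorem then gives $\rho(\chi(\sigma)u_i)\le\vartheta\rho$. Applying \eqref{eq:rate} to the linear factors of $\chi$ in turn, we find $\rho\le\max\{\vartheta\rho,\mu_0\}$ for some $\mu_0<1$. This is impossible. Hence $\rho(u_i)<1$, and the case $i=s$ is the assertion.
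\end{proof}

\section{Invariant fields and theorems from algebraic geometry}\label{sec:background}

\subsection{Known results}

For a dominant rational self-map $g$ of a projective variety of positive dimension, $\lambda_1(g)$ denotes the exponential growth rate of the degrees of $g^k$ with respect to an ample divisor. We will use the following four theorems.

\begin{theorem}[{\cite[Theorem 0.2]{DF}}]\label{thm:DF}
Let $g$ be a birational self-map of a smooth complex projective surface with $\lambda_1(g)=1$. Then either the degrees of $g^k$ are bounded, or $g$ preserves a rational or an elliptic fibration.
\end{theorem}

\begin{theorem}[\cite{Zar}]\label{thm:Zar}
If $\C\subset L\subset K$ is a field with $\trdeg_\C L\le2$, then $R\cap L$ is a finitely generated $\C$-algebra.
\end{theorem}

\begin{theorem}[{Kawamata--Viehweg, \cite[Theorem 9.1.18]{Laz}}]\label{thm:KV}
Let $\Theta$ be a nef and big $\mathbb{Q}$-divisor on a smooth complex projective variety $Y$, whose fractional part has simple normal crossing support. Then $H^1(Y,K_Y+\lceil\Theta\rceil)=0$.
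\end{theorem}

\begin{theorem}[{\cite[Remark 1.3 and Theorem 1.4]{Xie}}]\label{thm:Xie}
There is an algorithm which, given $l\in\mathbb{N}$ and equations over $\mathbb{Q}$ for a projective variety and a dominant rational self-map $g$, computes $\tilde\lambda$ with $\tilde\lambda<\lambda_1(g)<\tilde\lambda+2^{-l}$.
\end{theorem}

\subsection{Heights}\label{sec:heights}

Let $F\supset\C$ be a proper subfield that is algebraically closed in $K$, and let $F[R]\subset K$ be the $F$-algebra generated by $R$. Choose a normal projective model of $K$ over $F$ that contains the normalisation of $\operatorname{Spec}F[R]$ as an open set. The \emph{height} $H_F(h)$ of $h\in K$ is the degree of its polar divisor. For $F=\C$ we take projective space, so that $H_\C(P/Q)=\max\{\deg P,\deg Q\}$ for coprime $P,Q$.

We recall three standard properties; see \cite[Chapter 3]{Lan} for heights on function fields.
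\begin{itemize}
\item[(H1)] $H_F(h+h')$ and $H_F(hh')$ are at most $H_F(h)+H_F(h')$, and $H_F(1/h)=H_F(h)$. A root of a nonzero polynomial has height at most the sum of the heights of the coefficients.
\item[(H2)] A subset of $R$ has bounded height if and only if it spans a finite dimensional space over $F$. Indeed, all its poles lie on the finitely many boundary divisors.
\item[(H3)] On an intermediate field $L$, the height $H_F$ agrees up to bounded factors with the height on any normal projective model of $L$ over $F$. Both are comparable to the degree in $z$ of the irreducible relation between $h$ and a fixed transcendence basis $z$ of $L$ over $F$.
\end{itemize}

\subsection{Invariant fields}\label{sec:fields}

Let $S\subset R$ be a subalgebra. An element of $K$ that is algebraic over $S$ becomes integral over $S$, and hence a polynomial, after multiplication by some nonzero element of $S$. So the algebraic closure $L$ of $\Frac S$ in $K$ satisfies $L=\Frac(R\cap L)$. We say that such a field is \emph{generated by polynomials}.

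Since $f$ need not be dominant, we first find a field on which $\sigma$ acts. The prime ideals $\ker\sigma^k$ increase with $k$, and they are constant from the first repetition on, so for $k\ge n$. Thus $\sigma$ is injective on $\sigma^nR$. Let $K'$ be the algebraic closure of $\Frac\sigma^nR$ in $K$. A nonzero $P\in R\cap K'$ satisfies an equation over $\sigma^nR$ with nonzero constant term. Applying $\sigma$ to it shows that $0\ne\sigma P\in K'$. Hence $\sigma$ extends to an endomorphism of $K'$. Note that $K'=K$ exactly when $f$ is dominant.

\begin{definition}
A field $\C\subset F\subset K'$ is \emph{admissible} if $\sigma F\subset F$ and $F$ is algebraically closed in $K$. For admissible $F\ne K$, an element $h\in K'$ is \emph{$F$-bounded} if $\sup_kH_F(\sigma^kh)<\infty$.
\end{definition}

By (H1), the $F$-bounded elements form an admissible field containing $F$.

\begin{lemma}\label{lem:curve}
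Suppose $\lambda(f)=1$. Then $\sigma F=F$ for every admissible $F$. If $F\subset L$ are admissible and $\trdeg_FL=1$, then every element of $L$ is $F$-bounded.
\end{lemma}
\begin{proof}
Let $h=(h_1,\dots,h_r)$ be a transcendence basis of $F$, and let $x'$ consist of $n-r$ coordinates that are algebraically independent over $F$. By B\'ezout's theorem,
\[
[F:\sigma F]^k\le[F:\C(\sigma^kh)]\le[K:\C(\sigma^kh,x')]=O(d_k^r).
\]
Hence $\sigma F=F$. In the second statement $\sigma$ is therefore an automorphism of both $F$ and $L$. So for $h\in L\setminus F$ the degree $[L:F(\sigma^kh)]$ does not depend on $k$. This degree is the height of $\sigma^kh$ on the curve with function field $L$, and (H3) applies.
\end{proof}

\section{The Algorithm}\label{sec:algorithm}

The algorithm runs two searches in turn, one for a cascade and one for exponential degree growth. Let $Z$ be the Zariski closure of $f^n(\C^n)$. It is irreducible, it can be computed by elimination, and $f$ restricts to a dominant self-map of $Z$. The homomorphism $\sigma^n$ embeds $\C(Z)$ in $K$, and takes the components of $(f|_Z)^k$ to those of $f^{k+n}$. So if $\dim Z>0$, then (H3) gives
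\begin{equation}\label{eq:lambdaZ}
\lambda_1(f|_Z)=\lambda(f).
\end{equation}

\begin{algorithm}\label{alg}
If the origin is not linearly stable, answer ``no''. Otherwise compute $Z$, and answer ``yes'' if it is a point. Otherwise, for $l=1,2,\dots$, do the following.
\begin{enumerate}
\item[(a)] Test whether \eqref{eq:cascade} has a solution as in Definition \ref{def:cascade} in which $s$, the $N_i$ and the degrees of all $u_i$, $M_i$, $b_i$ are at most $l$. If so, answer ``yes''.
\item[(b)] Compute $\tilde\lambda$ for $f|_Z$ by Theorem \ref{thm:Xie}. If $\tilde\lambda>1$, answer ``no''.
\end{enumerate}
\end{algorithm}

Linear stability is checked by the Schur--Cohn test. Step (a) asks whether one of finitely many systems of polynomial equations over $\mathbb{Q}$ has a complex solution, which is decidable by elimination. Termination is the subject of the next section.

\section{Structure of maps with $\lambda(f)=1$}\label{sec:structure}

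In this section $f$ may have arbitrary complex coefficients. Our aim is the following result.

\begin{theorem}\label{thm:structure}
A polynomial map of $\C^n$, $n\le3$, has $\lambda(f)=1$ if and only if it is a cascade.
\end{theorem}

For a cascade, induction on $i$ in \eqref{eq:cascade} gives $\deg\sigma^ku_i=O(k^{i-1})$, so $\lambda(f)=1$. From now on we assume $\lambda(f)=1$. Put $F_0:=\C$, and as long as $F_i\ne K'$ let $F_{i+1}$ be the field generated by the $F_i$-bounded polynomials. By \S\ref{sec:fields}, these fields are admissible, increasing and generated by polynomials, and $R\cap F_{i+1}$ consists exactly of the $F_i$-bounded polynomials.

The strategy is to show that this chain reaches $K'$, and that each step gives one level of a cascade. We need a bound on poles and the existence of an invariant fibration.

\subsection{Bound on poles}

\begin{lemma}\label{lem:poles}
Let $L\supset\C$ be algebraically closed in $K$, and let $e_1,\dots,e_N\in R$ be a basis of an $L$-subspace $U\subset K$. For $P\in U\cap R$ write $P=\sum_i c_i(P)e_i$. Let $Y$ be a normal variety, over a field containing $\C$, with function field $L$.
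\begin{enumerate}
\item The poles of all the $c_i(P)$ lie on finitely many prime divisors of $Y$.
\item Let $\mathcal{O}$ be the local ring of a prime divisor, with uniformiser $\pi$. If $\pi$ is not invertible in $\mathcal{O}[R]$, then the poles along this divisor have bounded order.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $L[R]\otimes_L\overline L$ is finitely generated and reduced. By the Nullstellensatz there are $L$-algebra homomorphisms $\varphi_1,\dots,\varphi_N:L[R]\to\overline L$ with $\det(\varphi_j(e_i))\ne0$. By Cramer's rule, $c_i(P)$ is a fixed linear combination of the $\varphi_j(P)$. So all $c_i(P)$ lie in one finitely generated $\C$-subalgebra of $\overline L$. Its generators are integral over the local rings of all but finitely many prime divisors, which proves the first part.

For the second part let $\hat{\mathcal{O}}\subset\hat L$ be the completions, and $A:=\mathcal{O}[R]\otimes_{\mathcal{O}}\hat{\mathcal{O}}$. This ring is Noetherian. It is contained in $K\otimes_L\hat L$, which is a domain because $L$ is algebraically closed in $K$. Since $A/\pi A=\mathcal{O}[R]/\pi\mathcal{O}[R]\ne0$, Krull's theorem gives $\bigcap_j\pi^jA=0$. Hence
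\[
\|h\|:=\inf\{2^{-j}\mid h\in\pi^jA\}
\]
is a norm on $U\otimes_L\hat L$, and $\|P\|\le1$ for $P\in U\cap R$. All norms on a finite dimensional space over a complete field are equivalent, so the coordinates $c_i(P)$ are bounded.
\end{proof}

\begin{corollary}\label{cor:module}
If in addition $L$ is generated by polynomials and $\trdeg_\C L\le2$, then $U\cap R$ is a finitely generated module over $S:=R\cap L$.
\end{corollary}
\begin{proof}
The ring $S$ is normal, and finitely generated by Theorem \ref{thm:Zar}. Take $Y=\operatorname{Spec}S$. Let $\mathfrak p$ be a prime of height one, with uniformiser $\pi\in\mathfrak p$. If $\pi$ were invertible in $S_{\mathfrak p}[R]$, we would have $s=\pi P$ with $s\in S\setminus\mathfrak p$ and $P\in R$. But then $P\in R\cap L=S$ and $s\in\mathfrak p$. So Lemma \ref{lem:poles} bounds all poles, and $U\cap R\subset a^{-1}\sum_iSe_i$ for some nonzero $a\in S$. Since $S$ is Noetherian, the claim follows.
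\end{proof}

\begin{corollary}\label{cor:descent}
Let $F\subset L\ne K$ be admissible, with $\trdeg_FL=1$ and $F$ generated by polynomials. If there is an $L$-bounded polynomial $P\notin F$, then there is an $F$-bounded polynomial outside $F$.
\end{corollary}
\begin{proof}
If $R\cap L\not\subset F$, this follows from Lemma \ref{lem:curve}. Otherwise $F[R]\cap L=F$, since $F[R]$ is the localisation of $R$ at the nonzero elements of $R\cap F$.

Let $Y$ be the normal projective curve over $F$ with function field $L$, and let $y$ be a closed point. By Riemann--Roch there is $h\in L\setminus F$ whose only pole is $y$. As $F[R]$ is normal and does not contain $h$, some valuation ring of $K$ contains $F[R]$ but not $h$. This valuation ring dominates $\mathcal{O}_y$. So the hypothesis of the second part of Lemma \ref{lem:poles} holds at every $y$.

Apply that lemma to the $L$-span $U$ of the $\sigma^kP$, which is finite dimensional by (H2). All $c_i(\sigma^kP)$ then lie in one Riemann--Roch space of $Y$. Hence the $\sigma^kP$ span a finite dimensional space over $F$, and $P$ is $F$-bounded.
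\end{proof}

\subsection{Invariant fibration}

The next lemma is the main step. It holds in every dimension.

\begin{lemma}\label{lem:fibration}
Let $f$ be dominant with $\lambda(f)=1$, and suppose that $F_2=F_1\ne K$. Then there is an admissible field $L$ with $F_1\subsetneq L\subsetneq K$.
\end{lemma}
\begin{proof}
Write $F:=F_1$, $S:=R\cap F$ and $r:=\trdeg_FK$. The elements of $S$ are the polynomials $P$ with $\deg\sigma^kP$ bounded. So $F$ is generated by a finite dimensional $\sigma$-invariant subspace of $S$ containing $1$. Let $t=(t_1,\dots,t_s)$ be a basis of it, and $\tau:=\max_i\deg t_i$. Then $\deg\sigma^kt_i\le\tau$ for all $k$. For general $x$ the fibre $X_x:=t^{-1}(t(x))$ is smooth and irreducible of dimension $r$, and $f(X_x)\subset X_{f(x)}$.

\medskip\noindent\emph{Step 1: an almost invariant filtration.}
Put $m:=4(n+2)$ and $N:=\binom{2^rm+r}{r}$. For $q>1$ define
\[
w(P):=\sup_{k\ge0}q^{-k}\deg\sigma^kP,\qquad R_D:=\{P\in R\mid w(P)\le D\}.
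\]
Each $R_D$ is a finite dimensional vector space containing $1$, and $\sigma R_D\subset R_{qD}$. Let $\omega$ be the minimum of $w$ on $R\setminus S$. As $q\downarrow1$ the spaces $R_{2(n+2)\tau}$ decrease, and their intersection lies in $S$. We may therefore fix $q$ so that
\begin{equation}\label{eq:q}
q^{N+r}\le2,\qquad\omega>2(n+2)\tau.
\end{equation}
Since $\lambda(f)=1$, there is $\ell\ge1$ with $d_\ell\le q^\ell$. As $\deg\sigma^{k+\ell}P\le d_\ell\deg\sigma^kP$, the supremum defining $w$ is attained at some $k<\ell$.

If $FR_D=FR_{qD}$ for some $D\ge\omega$, then this finite dimensional $F$-space is $\sigma$-invariant. It would contain an $F$-bounded polynomial outside $F$, contrary to $F_2=F_1$. Hence $\dim_FFR_{\omega q^N}>N$. Set
\[
W_j:=R_{2\omega q^{-j}},\qquad j=0,\dots,r.
\]
By \eqref{eq:q} we have $\dim_FFW_r>N$.

Let $k_0\subset\C$ be a countable algebraically closed field over which $f$, $t$ and the $W_j$ are defined. Call $x\in\C^n$ \emph{generic} if its coordinates are algebraically independent over $k_0$. Any two generic points are conjugate under $\operatorname{Aut}(\C/k_0)$. For generic $x$, for $W$ one of the $W_j$ and for $\mu\ge1$, define
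\[
B_x(W,\mu):=\{y\in X_x\mid P(y)=0\text{ for all }P\in W\text{ with }\operatorname{ord}_xP\ge\mu\}.
\]
Here and below, orders at points refer to the restriction to the fibre. The dimension $b(W,\mu)$ of this set at $x$ does not depend on $x$. It is nondecreasing in $\mu$ and nonincreasing in $W$. So the numbers $\beta_j:=b(W_j,2^jm)$ are nondecreasing.

The restriction of $W_r$ to $X_x$ has dimension $\dim_FFW_r>N$. It therefore contains a nonzero function of order at least $2^rm$ at $x$, and so $\beta_r<r$.

\medskip\noindent\emph{Step 2: $\beta_0\ge1$.}
Suppose that $x$ is isolated in $B_x(W_0,m)$. We will construct $P\in R\setminus S$ with $w(P)<\omega$.

By Lemma \ref{lem:curve}, $f$ is birational. So $P\mapsto-\deg\sigma^kP$ defines a divisorial valuation centred at infinity. Choose a smooth projective compactification $Y$ of $\C^n$, with simple normal crossing boundary, on which these valuations for $k<\ell$ are boundary divisors $E_k$. We may also assume that the linear systems $W_0$ and $\operatorname{span}(t)$ have no base points on $Y$. Let $G$ and $T$ be the polar divisors of their general elements. Then
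\[
\Theta:=\tfrac14G+(n+2)T
\]
is nef and supported on the boundary. By \eqref{eq:q}, its coefficient along $E_k$ satisfies
\begin{equation}\label{eq:Theta}
\Theta_k\le\tfrac12\omega q^k+(n+2)\tau<\omega q^k.
\end{equation}

Let $\Gamma\subset Y$ be an irreducible curve through $x$. If $t$ is constant on $\Gamma$, then some $P\in W_0$ with $\operatorname{ord}_xP\ge m$ does not vanish identically on $\Gamma$, so $G\cdot\Gamma\ge m\operatorname{mult}_x\Gamma$. Otherwise some $t_i-t_i(x)$ does not vanish identically on $\Gamma$, so $T\cdot\Gamma\ge\operatorname{mult}_x\Gamma$. In both cases
\[
\Theta\cdot\Gamma\ge(n+2)\operatorname{mult}_x\Gamma.
\]
Let $p$ be the blow-up of $x$, with exceptional divisor $E$. We have shown that $p^*\Theta-(n+2)E$ is nef. Hence $\Theta^n\ge(n+2)^n$, and $p^*\Theta-(n+1)E$ is nef and big. The blow-up has canonical divisor $p^*K_Y+(n-1)E$, so Theorem \ref{thm:KV} gives
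\[
H^1\big(Y,\mathcal{O}_Y(K_Y+\lceil\Theta\rceil)\otimes\mathfrak m_x^2\big)=0.
\]
Thus the sections of $K_Y+\lceil\Theta\rceil$ realise every $1$-jet at $x$. These sections are forms $\eta=P\,dx_1\wedge\dots\wedge dx_n$ with $P\in R$. Choose one for which $P$ is not constant on $X_x$, so that $P\notin S$.

The order of the pole of $\eta$ along $E_k$ equals that of $(f^k)^*\eta$ along the hyperplane at infinity. Therefore
\[
\deg\sigma^kP+\deg\det Df^k+n+1\le\lceil\Theta_k\rceil,\qquad k<\ell.
\]
By \eqref{eq:Theta} we get $w(P)<\omega$, a contradiction.

\medskip\noindent\emph{Step 3: the base loci form a fibration.}
We now have $1\le\beta_0\le\dots\le\beta_r\le r-1$, so $\beta_j=\beta_{j+1}=:\beta$ for some $j$. Put $W:=W_{j+1}$, $W':=W_j$ and $\mu:=2^jm$. Then
\begin{equation}\label{eq:stable}
W+\sigma W\subset W',\qquad b(W',\mu)=b(W,\mu)=b(W,2\mu)=\beta.
\end{equation}
Let $\Lambda$ be a $\beta$-dimensional component of $B_x(W,\mu)$ through $x$. We claim that every $P\in W$ with $\operatorname{ord}_xP\ge2\mu$ has order at least $\mu$ at all points of $\Lambda$. The argument is that of \cite{EKL}.

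The point $x$ is a generic point of $X_x$ over the algebraic closure $k_1$ of $k_0(t(x))$. So for $x'$ in a Zariski neighbourhood of $x$ in $X_x$, defined over $k_1$, the elements of $W$ of order at least $\mu$ at $x'$ form a vector bundle, and likewise for $2\mu$. Over this neighbourhood the set
\[
I:=\{(x',y)\mid y\in B_{x'}(W,\mu)\}
\]
is closed and defined over $k_1$. Let $I_0$ be a component of $I$ containing $\{x\}\times\Lambda$. It contains $(x,x)$, hence the diagonal, and so it dominates the second factor.

Extend $P$ to a regular family $P_{x'}\in W$, for $x'$ near $x$, with $\operatorname{ord}_{x'}P_{x'}\ge2\mu$. Its derivatives in $x'$ of order at most $\mu$ lie in $W$ and have order at least $\mu$ at $x'$. So they vanish on $I_0$. At a general point of $I_0$ the $x'$-directions span the normal space, because the second projection is a submersion there. Hence $P_{x'}(y)$ has multiplicity greater than $\mu$ at general points of $I_0$, and by semicontinuity at the points of $\{x\}\times\Lambda$. This proves the claim.

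Let $y$ be a generic point of $\Lambda$ over the algebraic closure of $k_0(x)$. It specialises to $x$, so it is generic in $\C^n$. The claim gives $B_y(W,\mu)\subset B_x(W,2\mu)$. By \eqref{eq:stable}, $\Lambda$ is a component of the latter set, and it is the only one through $y$. Comparing dimensions, $\Lambda$ is the only component of $B_y(W,\mu)$ through $y$.

By conjugation, for every generic $x$ the set $B_x(W,\mu)$ has a unique component $\Lambda_x$ through $x$. Moreover $\Lambda_y=\Lambda_x$ for a generic point $y$ of $\Lambda_x$. By uniqueness $\Lambda_x$ is defined over $k_0(x)$. Its Chow point is therefore a rational function of $x$, whose general fibres have the $\Lambda_x$ as closures. Let $L$ be the field of rational functions that are constant on these fibres. It is algebraically closed in $K$, contains $F$, and has $\trdeg_LK=\beta$. So $F\subsetneq L\subsetneq K$.

\medskip\noindent\emph{Step 4: invariance.}
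The set $B_x(W',\mu)$ lies in $B_x(W,\mu)$ and has dimension $\beta$ at $x$, so it contains $\Lambda_x$. If $P\in W$ has order at least $\mu$ at the generic point $f(x)$, then $\sigma P\in W'$ has order at least $\mu$ at $x$, and so vanishes on $\Lambda_x$. Thus $f(\Lambda_x)\subset B_{f(x)}(W,\mu)$, and by irreducibility $f(\Lambda_x)\subset\Lambda_{f(x)}$. Hence $\sigma L\subset L$.
\end{proof}

\subsection{Construction of the cascade}

\begin{lemma}\label{lem:surface}
An admissible field $L$ with $\trdeg_\C L\in\{1,2\}$ contains a nonconstant $\C$-bounded function. If $L$ is generated by polynomials, then $F_1\ne\C$.
\end{lemma}
\begin{proof}
Both claims are clear if all of $L$ is $\C$-bounded. By Lemma \ref{lem:curve} this is so in transcendence degree one. Otherwise $\sigma$ induces a birational map $g$ of a surface with function field $L$, and $\lambda_1(g)=1$ by (H3). By Theorem \ref{thm:DF}, either all of $L$ is $\C$-bounded, or $L$ contains an admissible field $L_1$ of transcendence degree one. In the latter case Lemma \ref{lem:curve} shows that $L_1$ is $\C$-bounded and that $L$ is $L_1$-bounded. The second claim then follows from Corollary \ref{cor:descent} applied to $\C\subset L_1$.
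\end{proof}

\begin{lemma}\label{lem:grow}
Let $n\le3$. If $F_i\ne K'$, then $F_{i+1}\ne F_i$.
\end{lemma}
\begin{proof}
Suppose that $i$ is the least index with $F_{i+1}=F_i\ne K'$. By Lemma \ref{lem:curve}, $\trdeg_{F_i}K'\ge2$.

If $i\ge1$, this forces $i=1$, $n=3$, $K'=K$ and $\trdeg_\C F_1=1$. Lemma \ref{lem:fibration} gives an admissible $L$ with $\trdeg_{F_1}L=\trdeg_LK=1$. Every polynomial is $L$-bounded by Lemma \ref{lem:curve}. So Corollary \ref{cor:descent} gives $F_2\ne F_1$, a contradiction.

Hence $F_1=\C$. Lemma \ref{lem:surface} excludes $\trdeg_\C K'=2$, so $n=3$ and $f$ is dominant. Let $J:=\det Df$.

Suppose first that $J$ is constant. Lemmas \ref{lem:fibration} and \ref{lem:surface} give a nonconstant $\C$-bounded function $P/Q$, with $P$ and $Q$ coprime. The fibres of $f^k$ are finite, so preimages of sets of codimension two have codimension at least two. Thus $\sigma^kP$ and $\sigma^kQ$ are coprime. Therefore $P$ and $Q$ are themselves $\C$-bounded, contradicting $F_1=\C$.

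Suppose now that $J$ is not constant. The algebraic closure in $K$ of $\C(J,\sigma J,\dots)$ is admissible and generated by polynomials. By Lemma \ref{lem:surface} it must be $K$. So each coordinate is algebraic over $\C[J,\dots,\sigma^lJ]$ for some $l$, and hence divides a nonzero element of this ring. With $a_k:=\deg\sigma^kJ$ and $a_{k+j}\le d_ja_k$, this gives $d_k\le Ca_k$. By the chain rule,
\[
a_0+\dots+a_{k-1}=\deg\det Df^k\le3d_k\le3Ca_k.
\]
These partial sums therefore grow exponentially, and so does $d_k$. This contradicts $\lambda(f)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
By Lemma \ref{lem:grow} we have $\C=F_0\subsetneq\dots\subsetneq F_p=K'$ with $p\le3$. Each $S_i:=R\cap F_i$ is finitely generated, by Theorem \ref{thm:Zar} or because it equals $R$.

For $i<p$ take finitely many generators of $S_{i+1}$, and let $U$ be the $F_i$-span of their $\sigma$-orbits. It is finite dimensional by (H2). By Corollary \ref{cor:module}, $U\cap R$ is a finitely generated $S_i$-module, and it is $\sigma$-invariant. Let $u_{i+1}$ be a vector of generators of this module. Then $S_{i+1}=\C[u_1,\dots,u_{i+1}]$ by induction, and $\sigma u_{i+1}=M_{i+1}u_{i+1}$ for a matrix $M_{i+1}$ with entries in $S_i$.

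Finally put $u_{p+1}:=(x,f(x),\dots,f^{n-1}(x))$. Composition with $f$ shifts these blocks, and the components of $f^n$ lie in $\sigma^nR\subset S_p$. So \eqref{eq:cascade} holds with $s=p+1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Statements 3 and 4 are equivalent by Theorem \ref{thm:structure}, and 1 implies 2 by definition.

Assume 2. Then $\lambda(f)=1$ by Theorem \ref{thm:escape}. So $f$ is a cascade by Theorem \ref{thm:structure}, and Theorem \ref{thm:attract} gives 5. Cauchy's estimates then give $Df(0)^k=O(\theta^k)$. Hence the origin is linearly stable, and in particular Lyapunov stable. Thus 2 implies 1, 3 and 4.

Assume 4. The origin attracts a neighbourhood, so Theorem \ref{thm:attract} gives 5.

Assume 5, and let $f^k_i$ denote the components of $f^k$. The series
\[
V:=\sum_{k\ge0}\sum_{i=1}^n(f^k_i)^2
\]
converges locally uniformly on $\C^n$, and its sum has the properties in 6.

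Finally, 6 gives $\sum_k\|f^k(x)\|^2\le V(x)$ for real $x$, and hence 2. This proves the equivalences.

It remains to consider Algorithm \ref{alg}. If the origin is not linearly stable, the answer ``no'' is correct by 3. If $Z$ is a point, then $f^n=0$ and the answer ``yes'' is correct. An answer in step (a) is correct by 4, and an answer in step (b) is correct by 3 and \eqref{eq:lambdaZ}. If $\lambda(f)=1$, then step (a) succeeds for some $l$ by Theorem \ref{thm:structure}. If $\lambda(f)>1$, then step (b) succeeds once $2^{-l}<\lambda(f)-1$. So the algorithm always stops with the correct answer.\qed

\begin{remark}
Rationality of the coefficients is used only in Theorem \ref{thm:escape} and in the algorithm. In particular, statement 3 implies global asymptotic stability for arbitrary real coefficients.

The restriction $n\le3$ enters only through Theorem \ref{thm:structure}. For rational coefficients in any dimension, \S\ref{sec:stability} shows that $\lambda(f)=1$ is necessary for global asymptotic stability and that statement 4 is sufficient. We do not settle decidability for $n\ge4$, and we give no bound on the running time of Algorithm \ref{alg}.
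\end{remark}

\end{document}
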